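\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{On the Euclidean distortion of subspaces\\ of weak Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $n$-dimensional subspaces of a weak Hilbert space are known to lie within
distance $O(\log n)$ of $\ell_2^n$. We improve this to $O(\log\log n)$, and for
every $\theta<1$ we construct a weak Hilbert space in which the distance reaches
$c(\log\log n)^\theta$. We also answer a question of Johnson and Naor: a weak
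Hilbert space is $n^\ep$-Hilbertian for every $\ep>0$, but it need not be
log-Hilbertian.
\end{abstract}

\section{Introduction}

How far from Euclidean can the finite dimensional subspaces of a weak Hilbert
space be? Let $d_n(X)$ be the supremum of the Banach--Mazur distances to
$\ell_2^n$ of the $n$-dimensional subspaces of $X$. Pisier proved that
$d_n(X)=O(\log n)$ if $X$ is weak Hilbert \cite{P1,P2}, and to our knowledge this
has remained the best general estimate. The familiar examples lie far below it. For
the 2-convexified Tsirelson space $T^{(2)}$ the growth is slower than that of any
iterated logarithm \cite{B}. Nielsen and Tomczak-Jaegermann \cite{NT} showed that
the same is true of every weak Hilbert space with an unconditional basis. It has
been open whether the basis is needed.

A related question was raised by Johnson and Naor. Call $X$
\emph{$h$-Hilbertian} if every $n$-dimensional subspace of $X$ contains a subspace
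of codimension $O(h(n))$ at bounded distance from a Euclidean space. They proved
that $T^{(2)}$ is log-Hilbertian. They asked \cite[Section 4]{JN} whether every weak
Hilbert space is log-Hilbertian, or at least $h$-Hilbertian for some $h(n)=o(n)$.

We answer these questions. Our first result (Theorem~\ref{thm:upper}) is that a
weak Hilbert space satisfies $d_n(X)=O(\log\log n)$ and is $n^\ep$-Hilbertian for
all $\ep>0$. The second (Theorem~\ref{thm:lower}) gives, for each $\theta<1$, a
weak Hilbert space $X_\theta$ with $d_n(X_\theta)\ge c(\log\log n)^\theta$ which is
not $h$-Hilbertian for any $h(n)=n^{o(1)}$. Thus the first estimate has the right
exponent and the second cannot be improved. Along the way we show that in a space
of weak cotype 2 the cotype 2 constant of an $n$-dimensional subspace is
$O(\log\log n)$. The earlier bound, due to Milman and Pisier \cite{MP}, is
$O(\log n)$; see \cite{J} for iterated logarithm estimates under weak cotype $q>2$.

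The method has some resemblance to the work of Odell and Tomczak-Jaegermann \cite{OT} on the
norms of $T(S_n,2^{-n})$. They study such a norm through a family of norms indexed
by the levels at which an admissible tree may stop. Taking one more average moves
the index by one level at a bounded cost, and their test vector is a sum of one
piece from each level. A similar pattern appears twice here, with dimensions in place of
Schreier classes. For the upper bounds we attach to a random vector a family of
quantities indexed by the order of averaging, and show that weak cotype 2 allows
the index to be moved at a bounded cost (Lemma~\ref{lem:shift}). For the examples
we define a norm by prescribing the level from which each of many functionals is
counted. A prescription that is too large becomes admissible when it is moved by two
levels (Lemma~\ref{lem:step}), and the test vectors have one piece at each level.
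We borrow the minimax argument behind Kwapie\'n's theorem \cite{K} and a
dyadic form of Babenko's conditional bases of Hilbert space \cite{Ba}.

Section~\ref{sec:prelim} collects the background. The upper bounds are proved in
Section~\ref{sec:upper} and the examples are built in Section~\ref{sec:lower}.
Section~\ref{sec:further} draws two consequences, and Section~\ref{sec:problems}
lists what we leave open. For unexplained notions we refer to \cite{P2} and
\cite{TJ}.

\section{Preliminaries}\label{sec:prelim}

All spaces are real. For a finite dimensional space $E$ we write $d(E)$ for its
distance to $\ell_2^{\dim E}$. Euclidean norms are denoted by $|\cdot|$. We set
$L(n)=\log\log(n+15)$.

A space $X$ is \emph{weak Hilbert} if there are $\delta>0$ and $C<\infty$ such that
each finite dimensional $E\subseteq X$ contains a subspace $F$ with
$\dim F\ge\delta\dim E$ and $d(F)\le C$ which is the range of a projection on $X$
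of norm at most $C$. Given $h:\N\to[1,\infty)$, the space $X$ is
\emph{$h$-Hilbertian} if for some $C$ each $n$-dimensional $E\subseteq X$ contains
a subspace $F$ of codimension at most $Ch(n)$ with $d(F)\le C$.

For $u:\ell_2^n\to Y$ let $\ell(u)=(\E\|ug\|^2)^{1/2}$, where $g$ is a standard
Gaussian vector, and let $\pi_2$ denote the 2-summing norm. We recall that
$\ell(uB)\le\|B\|\ell(u)$ for operators $B$ on $\ell_2^n$, and that
\begin{equation}\label{eq:trace}
|\tr(vu)|\le\pi_2(v)\pi_2(u)\qquad\text{for } v:Y\to\ell_2^n .
\end{equation}
The following is the part of the theory of weak Hilbert spaces that we need
\cite{P1}, \cite[Chapters 10--12]{P2}.

\begin{prop}\label{prop:pisier}
Let $X$ be weak Hilbert. There is $w\ge1$ such that if $Y$ is a finite dimensional
subspace of $X$, or the dual of one, then every $u:\ell_2^n\to Y$ has the following
properties.

{\rm a)} For each $k\in\N$ there is an orthogonal projection $P$ of rank less than
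$k$ with $\|u(I-P)\|\le wk^{-1/2}\ell(u)$.

{\rm b)} $\ell(u)\le w\sup\{|\tr(u^*z)| : z:\ell_2^n\to Y^*,\ \ell(z)\le1\}$.
\end{prop}

Property a) is the definition of \emph{weak cotype 2} with constant $w$, and b) is
$K$-convexity.

A centered Gaussian vector $G$ in a finite dimensional normed space satisfies
\begin{equation}\label{eq:ball}
\Prob\Bigl(\|G\|\ge\tfrac16(\E\|G\|^2)^{1/2}\Bigr)\ge\tfrac23 .
\end{equation}
Indeed, suppose $\Prob(\|G\|<s)>1/3$. Then $\ip{\phi}{G}$ has standard deviation
at most $2.4s$ whenever $\|\phi\|\le1$. By the Gaussian Poincar\'e inequality so does
$\|G\|$, and Chebyshev's inequality gives $\E\|G\|^2<36s^2$.

We use the minimax theorem in the form of Ky Fan's lemma. If each member of a convex
set of continuous affine functions on a compact convex set is nonnegative somewhere,
then they are all nonnegative at a common point. It gives the following variant of
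Kwapie\'n's criterion.

\begin{lemma}\label{lem:dom}
Let $\dim E=n$ and $A,B\ge0$. Suppose that
$\pi_2(u)^2\le A\pi_2(u^*)^2+B\|u\|^2$ for all $u:\ell_2^n\to E$. Then there are
$T,v:E\to\ell_2^n$ with $\|T\|\le1$ and $\pi_2(v)\le1$ such that
$$\|y\|^2\le A|Ty|^2+B|vy|^2\qquad\text{for all } y\in E .$$
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the set of quadratic forms $|T\cdot|^2$ with $\|T\|\le1$, and let
$\mathcal R$ be the set of forms $|v\cdot|^2$ with $\pi_2(v)\le1$. Both sets are convex and
compact. Given $y_1,\dots,y_N\in E$, define $u:\ell_2^N\to E$ by $ue_i=y_i$. The
hypothesis applies to $u$, since its rank is at most $n$. Moreover
$$\sum_i\|y_i\|^2\le\pi_2(u)^2,\qquad
\max_{q\in\mathcal Q}\sum_iq(y_i)=\pi_2(u^*)^2,\qquad
\max_{r\in\mathcal R}\sum_ir(y_i)\ge\|u\|^2 .$$
Hence $(q,r)\mapsto\sum_i\bigl(Aq(y_i)+Br(y_i)-\|y_i\|^2\bigr)$ is nonnegative
somewhere on $\mathcal Q\times\mathcal R$. These functions form a convex cone, and
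Ky Fan's lemma applies.
\end{proof}

\section{Bounding the numbers $d_n(X)$}\label{sec:upper}

This section is devoted to the following theorem.

\begin{thm}\label{thm:upper}
Let $X$ be a weak Hilbert space.

{\rm a)} There is $C<\infty$ such that $d_n(X)\le C\log\log n$ for all $n\ge3$.

{\rm b)} For every $\ep>0$, $X$ is $n^\ep$-Hilbertian.
\end{thm}

Throughout the section $C$ denotes constants that depend only on $w$ and on the
integer $t$ introduced below.

We begin with a finite dimensional space $Y$ of weak cotype 2 with constant $w$,
and an integer $R\ge32$. For a square integrable random vector $\xi$ in $Y$ put
$$\sigma(\xi)=\sup_{\|\phi\|\le1}\bigl(\E\ip{\phi}{\xi}^2\bigr)^{1/2},\qquad
\xi'=R^{-1/2}\sum_{a=1}^Rg_a\xi_a .$$
Here the $\xi_a$ are copies of $\xi$, the $g_a$ are standard Gaussian variables,
and all of them are independent. The \emph{average of order $i$} is defined by
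$\xi^{(0)}=\xi$ and $\xi^{(i+1)}=(\xi^{(i)})'$. Let
$$|\xi|_i=\max\bigl\{\lambda\ge0:\Prob(\|\xi^{(i)}\|\ge\lambda)\ge\tfrac12\bigr\}.$$
Then $|\xi'|_i=|\xi|_{i+1}$ and $\sigma(\xi')=\sigma(\xi)$.

\begin{lemma}\label{lem:shift}
For all $i\ge0$,
$\ |\xi|_i\le72w\,|\xi|_{i+1}+100\sqrt R\,\sigma(\xi)$.
\end{lemma}

\begin{proof}
It suffices to treat $i=0$. Put $\lambda=|\xi|_0$ and $\sigma=\sigma(\xi)$. We may
assume that $\lambda>100\sqrt R\,\sigma$. Let $\phi_a$ be a norm one functional,
chosen as a Borel function of $\xi_a$, with $\ip{\phi_a}{\xi_a}=\|\xi_a\|$. Let
$A=\{a\le R:\|\xi_a\|\ge\lambda\}$ and $N=|A|$.

By Chebyshev's inequality $\Prob(N<R/4)\le4/R\le1/8$. If $a\ne b$ then $\phi_a$
and $\xi_b$ are independent, so $\E\ip{\phi_a}{\xi_b}^2\le\sigma^2$. Thus with
probability at least $3/4$,
\begin{equation}\label{eq:good}
N\ge R/4\qquad\text{and}\qquad
\sum_{a\ne b}\ip{\phi_a}{\xi_b}^2\le8R^2\sigma^2 .
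\end{equation}

Fix a sample $(\xi_a)$ satisfying \eqref{eq:good} and define $u:\ell_2(A)\to Y$ by
$ue_a=\xi_a$. Weak cotype 2 with $k=\lceil N/2\rceil$ gives an orthogonal
projection $Q=(Q_{ab})$ of rank at least $N/2$ with
$\|uQ\|\le w(N/2)^{-1/2}\ell(u)$. The diagonal of $Q$ is nonnegative and its
Hilbert--Schmidt norm is at most $\sqrt N$. Therefore
$$N\|uQ\|\ge\sum_{a\in A}\ip{\phi_a}{uQe_a}
=\sum_{a,b\in A}Q_{ba}\ip{\phi_a}{\xi_b}
\ge\frac{\lambda N}2-\sqrt{8N}\,R\sigma\ge\frac{\lambda N}4 .$$
In the last step we used $R\sigma\le\lambda\sqrt R/100\le\lambda\sqrt N/50$. It
follows that $\ell(u)\ge\lambda\sqrt R/(12w)$.

Conditionally on this sample, $\xi'$ is a Gaussian vector with
$\E\|\xi'\|^2\ge\ell(u)^2/R$. By \eqref{eq:ball},
$\Prob(\|\xi'\|\ge\lambda/(72w))\ge\frac34\cdot\frac23=\frac12$. That is,
$|\xi|_1\ge\lambda/(72w)$.
\end{proof}

When $R$ is a fixed power of the dimension, an average of bounded order is already
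controlled by a Gaussian vector. This leads to the main estimate.

\begin{prop}\label{prop:cotype}
Let $m,t\in\N$ and $n\le m^t$. Then every $u:\ell_2^n\to Y$ satisfies
$$\pi_2(u)\le C\bigl(\ell(u)+\sqrt m\,\|u\|\bigr).$$
\end{prop}

\begin{proof}
Let $(y_k)$ be a finite sequence in $\ell_2^n$ with $\sum y_k\otimes y_k\le I$, and
suppose that $\Pi^2=\sum\|uy_k\|^2>0$. We have to estimate $\Pi$. Discard those
$y_k$ for which $\|uy_k\|^2\le\Pi^2|y_k|^2/(2n)$. Since $\sum|y_k|^2\le n$, the sum
$\lambda^2$ of the remaining terms $\|uy_k\|^2$ lies between $\Pi^2/2$ and $\Pi^2$.

Let $\zeta$ be the random vector which, for each remaining $k$, takes the value
$\lambda y_k/\|uy_k\|$ with probability $\|uy_k\|^2/\lambda^2$. Then
$$\Sigma:=\E\,\zeta\otimes\zeta\le I,\qquad|\zeta|^2\le2n,\qquad
\|u\zeta\|=\lambda .$$
So $\xi=u\zeta$ satisfies $|\xi|_0=\lambda$ and $\sigma(\xi)\le\|u\|$. Take $R=36m$
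and $i=2t$. Applying Lemma~\ref{lem:shift} $i$ times we get
\begin{equation}\label{eq:iterate}
\lambda\le C\bigl(|\xi|_i+\sqrt m\,\|u\|\bigr).
\end{equation}

Expanding the definition, $\xi^{(i)}$ is distributed as
$u\bigl(R^{-i/2}\sum_a\gamma_ag_a\zeta_a\bigr)$, where $a$ runs over $R^i$ indices.
The $\zeta_a$ are independent copies of $\zeta$, the $g_a$ are independent standard
Gaussians, and each $\gamma_a$ is a product of $i-1$ independent standard
Gaussians. The three families are independent of one another. Given
$(\gamma_a)$ and $(\zeta_a)$, the argument of $u$ is Gaussian with covariance
$$\Gamma=R^{-i}\sum_a\gamma_a^2\,\zeta_a\otimes\zeta_a
=\Bigl(R^{-i}\sum_a\gamma_a^2\Bigr)\Sigma+\Delta .$$
Given $(\gamma_a)$, the operator $\Delta$ is a sum of independent centered terms.
Hence
$$\E\|\Delta\|_{HS}^2\le R^{-i}\,3^i\,(2n)^2=4n^2(12m)^{-2t}\le1 ,$$
and so $\E\|\Gamma\|\le2$. Consequently
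$$|\xi|_i^2\le2\,\E\|\xi^{(i)}\|^2\le2\,\ell(u)^2\,\E\|\Gamma\|\le4\,\ell(u)^2 .$$
Together with \eqref{eq:iterate} this proves the proposition.
\end{proof}

\begin{cor}\label{cor:cotype}
Every $u:\ell_2^n\to Y$ satisfies $\pi_2(u)\le CL(n)\ell(u)$. In particular, in a
space of weak cotype 2 the Gaussian cotype 2 constant of an $n$-dimensional
subspace is $O(\log\log n)$.
\end{cor}

\begin{proof}
Let $K(n)$ be the best constant in $\pi_2(u)\le K(n)\ell(u)$, so that $K(1)=1$. For
$n\ge2$ put $m=\lceil\sqrt n\rceil$ and choose $P$ of rank less than $m$ with
$\sqrt m\,\|u(I-P)\|\le w\ell(u)$. Proposition~\ref{prop:cotype} with $t=2$ gives
$\pi_2(u(I-P))\le C\ell(u)$. As $P$ has rank at most $\lfloor\sqrt n\rfloor$, we
obtain $K(n)\le K(\lfloor\sqrt n\rfloor)+C$. Now iterate.
\end{proof}

From here on $X$ is weak Hilbert, and $Y$ is as in Proposition~\ref{prop:pisier}.
The preceding results then apply to both $Y$ and $Y^*$.

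\begin{prop}\label{prop:two}
Let $u:\ell_2^n\to Y$.

{\rm a)} For each $k\in\N$ there is an orthogonal projection $P$ of rank less than
$k$ with $\|u(I-P)\|\le CL(n)k^{-1/2}\pi_2(u^*)$.

{\rm b)} If $n\le m^t$ then $\pi_2(u)\le C\bigl(\pi_2(u^*)+\sqrt m\,\|u\|\bigr)$.
\end{prop}

\begin{proof}
Let $z:\ell_2^n\to Y^*$ satisfy $\ell(z)\le1$. By \eqref{eq:trace} and
Corollary~\ref{cor:cotype}, $|\tr(u^*z)|\le CL(n)\pi_2(u^*)$. Hence
$\ell(u)\le CL(n)\pi_2(u^*)$ by Proposition~\ref{prop:pisier}b), and a) follows from
Proposition~\ref{prop:pisier}a).

For b) choose $P$ of rank less than $m$ with $\|z(I-P)\|\le w/\sqrt m$. By
Proposition~\ref{prop:cotype}, $\pi_2(z(I-P))\le C$, and so
$|\tr(u^*z(I-P))|\le C\pi_2(u^*)$. On the other hand
$$|\tr(u^*zP)|=|\E\ip{u^*zPg}{Pg}|\le\|u\|\,\ell(zP)\,(\E|Pg|^2)^{1/2}
\le\sqrt m\,\|u\| .$$
Thus $\ell(u)\le C(\pi_2(u^*)+\sqrt m\,\|u\|)$, and we conclude by applying
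Proposition~\ref{prop:cotype} to $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $E$ be a finite dimensional subspace of $X$.

a) Let $D(n)$ be the best constant in $\pi_2(u)\le D(n)\pi_2(u^*)$ for
$u:\ell_2^n\to E$. Then $D(1)=1$. Suppose that $n\ge2$ and $\pi_2(u^*)\le1$.
Proposition~\ref{prop:two}a) gives $P$ of rank at most $\lfloor\sqrt n\rfloor$ with
$$\|u(I-P)\|\le CL(n)n^{-1/4}\le Cn^{-1/8}.$$
Proposition~\ref{prop:two}b) with $m=\lceil n^{1/4}\rceil$ and $t=4$ now yields
$\pi_2(u(I-P))\le C$. Therefore $D(n)\le D(\lfloor\sqrt n\rfloor)+C$, and hence
$D(n)\le CL(n)$. Lemma~\ref{lem:dom} with $B=0$ shows that $d(E)\le D(\dim E)$.

b) Let $n=\dim E$. Fix $t>1/\ep$ and put $m=\lceil n^{1/t}\rceil$. By
Proposition~\ref{prop:two}b) and Lemma~\ref{lem:dom} there are $C_0$, depending only on
$w$ and $t$, and operators $T,v:E\to\ell_2^n$ with $\|T\|\le1$, $\pi_2(v)\le1$ and
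$$\|y\|^2\le C_0|Ty|^2+C_0m|vy|^2\qquad\text{for } y\in E .$$
Apply Proposition~\ref{prop:two}a) to $v^*:\ell_2^n\to E^*$. We obtain an integer
$k\le CmL(n)^2$ and a projection $P$ of rank less than $k$ with
$C_0m\|(I-P)v\|^2\le1/2$. For $y$ in $F=\ker Pv$ it follows that
$$|Ty|^2\le\|y\|^2\le2C_0|Ty|^2 .$$
So $d(F)\le\sqrt{2C_0}$, and the codimension of $F$ is $O(mL(n)^2)=O(n^\ep)$.
\end{proof}

\section{Constructing the spaces $X_\theta$}\label{sec:lower}

We now show how little room for improvement Theorem~\ref{thm:upper} leaves.

\begin{thm}\label{thm:lower}
For every $0<\theta<1$ there is a separable weak Hilbert space $X_\theta$ with the
following properties.

{\rm a)} There is $c>0$ such that $d_n(X_\theta)\ge c(\log\log n)^\theta$ for all
$n\ge3$.

{\rm b)} If $\liminf_n\log h(n)/\log n=0$, then $X_\theta$ is not $h$-Hilbertian.
\end{thm}

Fix $\beta=1-\theta$. In this section $C$ and $c$ denote positive constants that
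depend only on $\beta$ and on the constants in the hypotheses. For $j\ge1$ put
$$s_j=2^{2^j},\qquad D_j=s_{j+4},\qquad H_j=\ell_2^{D_j}.$$
Thus $s_{j+1}=s_j^2$. We call $H_j$ the $j$-th \emph{level}. Let $H$ be the
algebraic orthogonal sum of the levels, and let $Q_j$ be the orthogonal projection of
$H$ onto $\bigoplus_{i\ge j}H_i$. A norm $\|\cdot\|$ on $H$ is \emph{graded} if for some $C$
and all $j$:
\begin{itemize}
\item[(G1)] $\|Q_j\|\le C$;
\item[(G2)] $C^{-1}|x|\le\|x\|\le C|x|$ for $x\in H_j$;
\item[(G3)] $d(F)\le C$ whenever $F\subseteq Q_jH$ and $\dim F\le s_j$.
\end{itemize}
The Euclidean norm is graded. The dual of a graded norm is the norm
$\|f\|_*=\sup\{\ip fx:x\in H,\ \|x\|\le1\}$ on $H$. It is finite by (G1) and (G2).
By (G1), the dual of $\|\cdot\|_*$ is equivalent to $\|\cdot\|$.

\begin{lemma}\label{lem:graded}
Let $\|\cdot\|$ be graded. Then $\|\cdot\|_*$ is graded, and the completion of
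$(H,\|\cdot\|)$ is weak Hilbert.
\end{lemma}

\begin{proof}
Clearly $\|\cdot\|_*$ satisfies (G1) and (G2). If $E\subseteq Q_jH$ then
$$E\subseteq H_j\oplus\dots\oplus H_{j+6}\oplus Q_{j+7}E .$$
Hence (G1)--(G3) give $d(E)\le C$ for the norm $\|\cdot\|$ as soon as
$\dim E\le s_{j+7}$.

Let $F\subseteq Q_jH$ have dimension $k\le s_{j+5}$. We claim that there is a
positive semidefinite quadratic form $q$ on $H$ with
\begin{equation}\label{eq:form}
q(f)\le\|f\|_*^2\ \text{ for } f\in H,\qquad
q(f)\ge c\|f\|_*^2\ \text{ for } f\in F .
\end{equation}
The forms satisfying the first condition make up a convex set, which is compact for
pointwise convergence. By Ky Fan's lemma it is enough to find in this set, for given
$f_a\in F$ with $\|f_a\|_*=1$ and given convex coefficients $\mu_a$, a form with
$\sum\mu_aq(f_a)\ge c$. This sum depends only on $\sum\mu_af_a\otimes f_a$. By
Carath\'eodory's theorem we may therefore assume that there are at most
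$k^2+1\le s_{j+7}$ vectors $f_a$.

By (G1) there are $x_a\in Q_jH$ with $\|x_a\|\le C$ and $\ip{f_a}{x_a}\ge1$. Their
span $E$ carries a Euclidean norm with $\|x\|\le|x|_E\le C\|x\|$. Put
$$q(f)=\sup\{\ip fx^2:x\in E,\ |x|_E\le1\}.$$
Then $q\le\|\cdot\|_*^2$, and $q(f_a)\ge c$ for every $a$. This proves the claim, and
with it (G3) for $\|\cdot\|_*$.

Now apply the claim to the graded norm $\|\cdot\|_*$. We obtain \eqref{eq:form}
with $\|\cdot\|$ in place of $\|\cdot\|_*$. So each $F\subseteq Q_jH$ of dimension
at most $s_{j+5}$ has $d(F)\le C$, and the $q$-orthogonal projection onto $F$ has
norm at most $C$.

Finally let $E\subseteq H$ have dimension $k\ge1$, and let $j$ be the least integer
with $\sum_{i\le j}D_i>k/2$. Then $k<4D_j\le s_{j+5}$, and $F=E\cap Q_jH$ has
dimension at least $k/2$. This is the weak Hilbert property for subspaces of $H$.
It passes to the completion by a small perturbation.
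\end{proof}

The levels will interact through a conditional basis of Hilbert space. A
\emph{dyadic interval} is a set of integers of the form $[b2^t,(b+1)2^t)$ with
$b,t\ge0$. For a finitely supported sequence $a=(a_j)_{j\ge1}$, with $a_0=0$, let
$$|a|_\beta^2=\sum_{I\text{ dyadic}}|I|^{-\beta}\Bigl(\sum_{j\in I}a_j\Bigr)^2 .$$
This is a Euclidean norm. Each unit vector $e_j$ has norm
$\kappa=(1-2^{-\beta})^{-1/2}$. For dyadic $I$ with $0\notin I$ we have
\begin{equation}\label{eq:dyadic}
\Bigl|\sum_{j\in I}a_j\Bigr|\le|I|^{\beta/2}|a|_\beta,\qquad
|\mathbf 1_I|_\beta\ge|I|^{1-\beta/2}.
\end{equation}
We also write $Q_ja$ for the restriction of $a$ to $[j,\infty)$, and $Q_\infty a=0$.

\begin{lemma}\label{lem:basis}
$|Q_ja|_\beta\le C|a|_\beta$ for all $j$ and $a$.
\end{lemma}

\begin{proof}
A dyadic interval that does not contain both $j-1$ and $j$ contributes to
$|Q_ja|_\beta^2$ either nothing or what it contributes to $|a|_\beta^2$. For each $t$
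there is at most one other dyadic interval $I$ of length $2^t$.

The maximal dyadic subintervals of $[j,\infty)$ have distinct lengths. If one of
them, $J$, has length $2^r$, put $\alpha_r=2^{-r\beta/2}|\sum_{i\in J}a_i|$.
Otherwise put $\alpha_r=0$. Then $\sum\alpha_r^2\le|a|_\beta^2$. The set
$I\cap[j,\infty)$ is a union of such intervals with $r<t$, so
$$2^{-t\beta/2}\Bigl|\sum_{i\in I,\ i\ge j}a_i\Bigr|
\le\sum_{r<t}2^{-(t-r)\beta/2}\alpha_r .$$
By Young's inequality the squares of the right hand sides, summed over $t$, are at
most $C|a|_\beta^2$.
\end{proof}

We next describe a way of producing new graded norms. Let $\Lambda$ be a countable
set and let $v_{j,l}\in H_j$ for $j\ge1$ and $l\in\Lambda$. Assume that for each $j$
only finitely many $v_{j,l}$ are nonzero. For $x\in H$ put
$A_lx=(\ip x{v_{j,l}})_{j\ge1}$. For $\tau:\Lambda\to\N\cup\{\infty\}$ define the
Euclidean seminorm
$$p_\tau(x)=\Bigl(\sum_{l\in\Lambda}|Q_{\tau(l)}A_lx|_\beta^2\Bigr)^{1/2}.$$
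Thus $\tau(l)$ is the level from which the index $l$ is counted. Call $\tau$
\emph{admissible} if $|\{l:\tau(l)\le j\}|\le s_j$ for all $j$, and let
$$p(x)=\sup\{p_\tau(x):\tau\text{ is admissible}\}.$$
For arbitrary sets $J_l\subseteq\N$ the triangle inequality gives
\begin{equation}\label{eq:levels}
\Bigl(\sum_l|\mathbf 1_{J_l}A_lx|_\beta^2\Bigr)^{1/2}
\le\kappa\sum_j\Bigl(\sum_{l:\,j\in J_l}\ip x{v_{j,l}}^2\Bigr)^{1/2}.
\end{equation}
In particular
\begin{equation}\label{eq:crude}
p(x)\le\kappa\sum_j\sqrt{s_j}\,\max_l|\ip x{v_{j,l}}| .
\end{equation}

\begin{lemma}\label{lem:step}
Let $\|\cdot\|_0$ be graded. Suppose that for some $M\ge1$,
\begin{equation}\label{eq:sparse}
\sum_j\sum_{l\in S_j}\ip x{v_{j,l}}^2\le M\|x\|_0^2
\quad\text{whenever $x\in H$ and $|S_j|\le s_{j+2}$ for all $j$.}
\end{equation}
Then $\|x\|=\|x\|_0+p(x)$ is a graded norm.
\end{lemma}

\begin{proof}
Since $A_lQ_j=Q_jA_l$, Lemma~\ref{lem:basis} gives (G1). For $x\in H_j$,
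\eqref{eq:levels} and \eqref{eq:sparse} give $p(x)\le C\|x\|_0$, and (G2) follows.

To prove (G3) let $F\subseteq Q_iH$ with $\dim F\le s_i$. Choose a Euclidean norm on
$F$ with $\|x\|_0\le|x|_F\le C\|x\|_0$, and set
$$\lambda_{j,l}=\sup\{\ip x{v_{j,l}}^2:x\in F,\ |x|_F\le1\},\qquad
B_j=\{l:\lambda_{j,l}>M/s_j^2\}.$$
If $j<i$ then $B_j$ is empty. Let $j\ge i$ and $|S|\le s_{j+2}$. Summing
\eqref{eq:sparse} over an orthonormal basis of $(F,|\cdot|_F)$ we find
$\sum_{l\in S}\lambda_{j,l}\le Ms_j$. As $s_j^3\le s_{j+2}$, this forces
$|B_j|<s_j^3$.

Define $\rho(l)=\min\{j:l\in B_j\}$, with $\min\emptyset=\infty$. Then
$$|\{l:\rho(l)\le j\}|\le\sum_{r\le j}s_r^3\le s_{j+2},$$
so $\rho+2$ is admissible. We shall show that $\|\cdot\|$ is $C$-equivalent on $F$
to the Euclidean norm $(|x|_F^2+p_\rho(x)^2)^{1/2}$.

The sequences $Q_{\rho(l)}A_lx$ and $Q_{\rho(l)+2}A_lx$ differ only in the
coordinates $\rho(l)$ and $\rho(l)+1$. Hence, by \eqref{eq:sparse},
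$$p_\rho(x)\le p_{\rho+2}(x)+\kappa\sum_{t=0}^1
\Bigl(\sum_j\ \sum_{l:\,\rho(l)+t=j}\ip x{v_{j,l}}^2\Bigr)^{1/2}
\le p(x)+C\|x\|_0 .$$

For the other direction let $\tau$ be admissible and $x\in F$. With
$J_l=\{j:\tau(l)\le j<\rho(l)\}$ we have
$$Q_{\tau(l)}A_lx=Q_{\tau(l)}Q_{\rho(l)}A_lx+\mathbf 1_{J_l}A_lx .$$
For each $j$ there are at most $s_j$ indices $l$ with $j\in J_l$, and none of them
belongs to $B_j$. Lemma~\ref{lem:basis} and \eqref{eq:levels} now give
$$p_\tau(x)\le Cp_\rho(x)+\kappa\sum_j(M/s_j)^{1/2}|x|_F
\le C\bigl(p_\rho(x)+|x|_F\bigr).$$
Taking the supremum over $\tau$ finishes the proof.
\end{proof}

We shall apply Lemma~\ref{lem:step} twice, to two systems of vectors which have
comparable covariances but are nearly orthogonal to each other. For $r\ge0$ let $I_r$
be the dyadic interval $[2^r,2^{r+1})$.

\begin{lemma}\label{lem:vectors}
For each $r\ge0$ there are a finite set $\Lambda_r$ and unit vectors
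$v_{j,l},v'_{j,l}\in H_j$, for $j\in I_r$ and $l\in\Lambda_r$, with the following
properties.

{\rm i)} For fixed $j$, any two of the $2|\Lambda_r|$ vectors $v_{j,l},v'_{j,l}$
have inner product at most $1/s_{j+2}$ in absolute value.

{\rm ii)} Let $I\subseteq I_r$ and put $z_l=\sum_{j\in I}v_{j,l}$ and
$z'_l=\sum_{j\in I}v'_{j,l}$. Let $\Sigma_I$ be the operator on
$\bigoplus_{j\in I}H_j$ which multiplies $H_j$ by $1/D_j$. Then both of the operators
$$\frac1{|\Lambda_r|}\sum_lz_l\otimes z_l\qquad\text{and}\qquad
\frac1{|\Lambda_r|}\sum_lz'_l\otimes z'_l$$
lie between $\frac12\Sigma_I$ and $\frac32\Sigma_I$.
\end{lemma}

\begin{proof}
Put $J=2^r$, $s=s_{2J+3}$ and $N=|\Lambda_r|=s^4$. Then
$D=\sum_{j\in I_r}D_j\le2s$. Let all the coordinates of the vectors $v_{j,l}$ and
$v'_{j,l}$ be independent random signs multiplied by $D_j^{-1/2}$. By Hoeffding's
inequality, i) fails with probability at most
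$$4JN^2\exp(-s_{J+3}/2).$$
This is less than $1/2$, since $\log_2N=2^{2J+5}$ and $s_{J+3}/2\ge2^{2J+13}$.

The signs of each of the two systems form an $N\times D$ matrix. Again by Hoeffding's
inequality, outside a set of probability at most $8s^2\exp(-s^2/32)<1/2$, any two
columns of the same matrix have inner product at most $N/(2D)$ in absolute value.
In that case the Gram matrix of any set of columns, divided by $N$, is within $1/2$
of the identity in operator norm. This gives ii).
\end{proof}

Let $\Lambda$ be the disjoint union of the sets $\Lambda_r$. For $l\in\Lambda_r$ and
$j\notin I_r$ put $v_{j,l}=v'_{j,l}=0$. Let $A_l,p$ and $A_l',p'$ be the maps and
seminorms associated with the two systems.

By i), the Gram matrix of at most $s_{j+2}$ vectors $v_{j,l}$ has norm at most 2.
So \eqref{eq:sparse} holds for the Euclidean norm, with $M=2$. By
Lemmas~\ref{lem:step} and~\ref{lem:graded}, the norm
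$$\|x\|_1=|x|+p(x)$$
and its dual $\|\cdot\|_{1*}$ are graded.

We check that the system $(v'_{j,l})$ satisfies \eqref{eq:sparse} for
$\|\cdot\|_{1*}$. Let $|S_j|\le s_{j+2}$ and let
$y=\sum_j\sum_{l\in S_j}b_{j,l}v'_{j,l}$ be a finite sum with $\sum b_{j,l}^2\le1$.
By i) we have $|y|\le\sqrt2$, and $|\ip y{v_{j,l}}|\le s_{j+2}^{-1/2}=1/s_j^2$ for
all $j$ and $l$. Thus $\|y\|_1\le C$ by \eqref{eq:crude}, and so
$\ip xy\le C\|x\|_{1*}$ for all $x\in H$. The supremum over $(b_{j,l})$ gives
\eqref{eq:sparse}. Therefore
$$\|x\|=\|x\|_{1*}+p'(x)$$
is graded. We define $X_\theta$ to be the completion of $H$ under this norm. It is
weak Hilbert by Lemma~\ref{lem:graded}.

\begin{lemma}\label{lem:far}
Let $I\subseteq I_r$ be a dyadic interval of length $K\ge2$ with least element $j$,
and let $E_I=\bigoplus_{i\in I}H_i\subseteq X_\theta$. If $F\subseteq E_I$ has
codimension at most $D_j/K$, then $d(F)\ge cK^\theta$.
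\end{lemma}

\begin{proof}
For $l\in\Lambda_r$ let $z_l$ and $z'_l$ be as in Lemma~\ref{lem:vectors}. The
function equal to $1$ at $l$ and to $\infty$ elsewhere is admissible. So
$|A_lx|_\beta\le p(x)$ and $|A'_lx|_\beta\le p'(x)$ for all $x\in H$. By
\eqref{eq:dyadic},
$$\ip{z_l}x=\sum_{i\in I}\ip x{v_{i,l}}\le K^{\beta/2}\|x\|_1,$$
which means that $\|z_l\|_{1*}\le K^{\beta/2}$. Also $p'(z_l)\le C$, by i) and
\eqref{eq:crude}. On the other hand $A'_lz'_l=\mathbf 1_I$. Hence
\begin{equation}\label{eq:gap}
\|z_l\|\le CK^{\beta/2},\qquad\|z'_l\|\ge K^{1-\beta/2}.
\end{equation}

Let $P$ be the orthogonal projection of $E_I$ onto $F$, and let $\E$ denote the
average over $l\in\Lambda_r$. Since $\|\Sigma_I\|=1/D_j$, property ii) gives
$\E|z_l-Pz_l|^2\le3/(2K)$. By (G2), $\|y\|\le C\sqrt K\,|y|$ on $E_I$. The same
applies to $z_l'$, and therefore
\begin{equation}\label{eq:perturb}
\E\|z_l-Pz_l\|^2\le C,\qquad\E\|z'_l-Pz'_l\|^2\le C .
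\end{equation}

Choose a Euclidean norm on $F$ with $\|x\|\le|x|_F\le d(F)\|x\|$. By ii),
$$\E\|Pz'_l\|^2\le\E|Pz'_l|_F^2\le3\,\E|Pz_l|_F^2\le3\,d(F)^2\,\E\|Pz_l\|^2 .$$
Combining this with \eqref{eq:gap} and \eqref{eq:perturb} we get
$K^{1-\beta/2}-C\le Cd(F)K^{\beta/2}$. Since $d(F)\ge1$, it follows that
$d(F)\ge cK^{1-\beta}=cK^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
a) It is enough to consider large $n$. Let $r$ be the largest integer with
$s_{2^{r+1}+4}\le n$. Then $\dim E_{I_r}\le n$ and $2^r\ge c\log\log n$.
Lemma~\ref{lem:far} with $F=E_{I_r}$ gives $d_n(X_\theta)\ge c(\log\log n)^\theta$.

b) Suppose that $X_\theta$ is $h$-Hilbertian with constant $C_0$. Let $K\ge2$ be a
power of 2. By the assumption on $h$ there is $n\ge s_{2K+4}$ with
$C_0h(n)\le n^{4^{-K}}/K$. Choose a positive multiple $j$ of $K$ with
$$s_{j+K+4}\le n<s_{j+2K+4}.$$
The dyadic interval $I=[j,j+K)$ is contained in some $I_r$. Moreover $\dim E_I\le n$
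and $D_j>n^{4^{-K}}$. Let $E\supseteq E_I$ have dimension $n$, and let $F\subseteq E$
have codimension at most $C_0h(n)$ and satisfy $d(F)\le C_0$. Then $F\cap E_I$ has
codimension at most $D_j/K$ in $E_I$. Lemma~\ref{lem:far} gives $C_0\ge cK^\theta$,
which is false for large $K$.
\end{proof}

\section{Further results}\label{sec:further}

Theorems~\ref{thm:upper}b) and~\ref{thm:lower}b) together identify all the functions
$h$ for which the question of Johnson and Naor has a positive answer.

\begin{cor}\label{cor:h}
Let $h:\N\to[1,\infty)$. Every weak Hilbert space is $h$-Hilbertian if and only if
$\liminf_n\log h(n)/\log n>0$.
\end{cor}

A space $X$ \emph{satisfies the Johnson--Lindenstrauss lemma} if any $n$ points of
$X$ can be mapped, linearly and with bounded distortion, into a subspace of $X$ of
dimension $O(\log n)$. Johnson and Naor \cite{JN} showed that $T^{(2)}$ has this
property. They also showed that it implies $d_n(X)\le2^{2^{O(\log^*n)}}$, a bound
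which grows more slowly than any iterated logarithm. Comparing this bound, and the
one from \cite{NT} quoted in the introduction, with Theorem~\ref{thm:lower}a), we
obtain the following.

\begin{cor}\label{cor:jl}
The weak Hilbert spaces $X_\theta$ do not satisfy the Johnson--Lindenstrauss lemma,
and they do not embed into any weak Hilbert space with an unconditional basis.
\end{cor}

\section{Problems}\label{sec:problems}

Our results do not decide the endpoint $\theta=1$. The constant in
Lemma~\ref{lem:basis}, and with it our estimate of the weak Hilbert constant of
$X_\theta$, tends to infinity as $\theta\to1$.

\begin{problem}
Is there a weak Hilbert space $X$ with $\limsup_nd_n(X)/\log\log n>0$? Or does
every weak Hilbert space satisfy $d_n(X)=O((\log\log n)^\theta)$ for some
$\theta<1$ depending on $X$?
\end{problem}

We have not shown that the exponent in Corollary~\ref{cor:cotype} is the right one.

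\begin{problem}
What is the largest possible order of growth of the cotype 2 constants of the
$n$-dimensional subspaces of a space of weak cotype 2?
\end{problem}

\end{document}
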